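\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LP}{\mathrm{LP}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{Sharpness of linear programming bounds for the minimization of theta functions on lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $E_8$ and Leech lattices are known to minimize the theta function $\theta_\Lambda(\alpha)=\sum_{p\in\Lambda}e^{-\pi\alpha|p|^2}$ because they attain the linear programming bound of Cohn and Kumar. We prove the converse. In dimension $d\ge4$, a lattice which attains this bound for one value of $\alpha$, or more generally for one completely monotone potential, is $E_8$ or the Leech lattice. In dimension $3$ we show that no auxiliary function with rapidly decaying remainders proves the optimality of the BCC or of the FCC lattice. The proof reduces the problem to one dimension by taking the squared length as a variable. A positivity argument then shows that a lattice which is not even unimodular has too many distinct vector lengths. Even unimodular lattices are treated by means of summation formulas with derivatives, which we construct in all dimensions divisible by $8$ other than $8$ and $24$.
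\end{abstract}

\noindent\textbf{AMS Classification:} Primary 74G65; Secondary 11F27, 11H31, 42B10\\
\textbf{Keywords:} Theta functions, Lattices, Linear programming bounds, Ground state.

\section{Introduction and main results}

Let $\Lambda\subset\R^d$ be a Bravais lattice of density one. We are concerned with the minimization of its theta function
\[
\theta_\Lambda(\alpha)=\sum_{p\in\Lambda}e^{-\pi\alpha|p|^2},\qquad\alpha>0,
\]
and of the energies obtained from it by superposition,
\begin{equation}\label{energy}
E_g(\Lambda)=\sum_{p\in\Lambda\setminus\{0\}}g(p)=\int(\theta_\Lambda(\alpha)-1)\,d\omega(\alpha),\qquad g(x)=\int e^{-\pi\alpha|x|^2}d\omega(\alpha).
\end{equation}
We call $g$ \emph{admissible} if $\omega$ is a nonzero positive measure on $(0,+\infty)$ and $g$ is finite for $x\ne0$ and integrable on $\{|x|>1\}$. By Bernstein's theorem, these are the nonzero completely monotone functions of $|x|^2$ whose lattice sums converge. They include the Gaussians and the powers $|x|^{-s}$ with $s>d$, which give the Epstein zeta function.

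\medskip\noindent
Among lattices, the minimizer of $\theta_\Lambda(\alpha)$ in dimension $2$ was found by Montgomery \cite{Mont}. Sarnak and Str\"ombergsson \cite{SS} conjectured that it is BCC or FCC in dimension $3$, and $D_4$ in dimension $4$. B\'etermin and Petrache \cite{BP} studied the three-dimensional problem, for lattices and for periodic stackings, by dimension reduction. Luo and Wei \cite{LW3,LW4} have recently proved both conjectures.

\medskip\noindent
The crystallization problem asks whether these lattices remain optimal among all configurations of density one. This is known for $\Z$ \cite{CK}, for $E_8$ and the Leech lattice \cite{CKMRV} and, according to the recent preprint \cite{OA}, for the triangular lattice. These proofs all use the same lower bound. Call $f:\R^d\to\R$ an \emph{auxiliary function} for $g$ if it is radial and continuous, $f$ and $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$ are integrable, $f\le g$ on $\R^d\setminus\{0\}$, and $\hat f\ge0$. Then every configuration of density one has energy per point at least
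\[
\LP(g):=\sup\{\hat f(0)-f(0):\ f\text{ is an auxiliary function for }g\},
\]
see \cite[Prop. 9.3]{CK} and \cite[Prop. 2.2]{CdCI}. Our goal is to determine the lattices whose optimality can be proved in this way.

\medskip\noindent
Earlier work on this question proceeds one dimension at a time, and mostly concerns the analogous bound of Cohn and Elkies \cite{CE} for sphere packings. That bound is conjectured not to be sharp for $d\notin\{1,2,8,24\}$. Computer-assisted dual bounds separate it from the best known packing in finitely many dimensions, see Cohn--Triantafillou \cite{CT}, Li \cite{Li} and de Courcy-Ireland--Dostert--Viazovska \cite{CDV}. Further evidence is given in \cite{ACHLT,Zhou,Zub}. For theta functions, a gap in dimension $3$ was observed numerically in \cite{CKMRV}.

\subsection{Lattices attaining the linear programming bound}

\noindent Our main result is the following converse to the theorem of Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}.

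\begin{thm}\label{thm1}
Let $d\ge4$, let $g$ be admissible and let $\Lambda\subset\R^d$ be a lattice of density one. Then $E_g(\Lambda)=\LP(g)$ if and only if $\Lambda$ is isometric to $E_8$ or to the Leech lattice. In particular, if $d\ge4$ and $d\ne8,24$, then
\[
\min_\Lambda E_g(\Lambda)>\LP(g)\qquad\text{for every admissible }g.
\]
\end{thm}

\noindent The theorem applies to each potential separately, and the auxiliary functions are only assumed to be integrable. For $d=4$ we use the minimality of $D_4$ from \cite{LW4}. For $d\ge5$ the proof does not require knowing the minimizing lattice.

\subsection{Reduction to even unimodular lattices}

\noindent A lattice is \emph{even unimodular} if $\Lambda^*=\Lambda$ and $|p|^2\in2\Z$ for all $p\in\Lambda$. Such lattices exist only when $8$ divides $d$. The ``only if'' part of Theorem \ref{thm1} splits into two statements, the first of which is proved in Section \ref{secradial}.

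\begin{thm}\label{thm2}
Let $d\ge4$. If a lattice $\Lambda\subset\R^d$ of density one satisfies $E_g(\Lambda)=\LP(g)$ for some admissible $g$, then it is even unimodular.
\end{thm}

\noindent An optimal $f$ touches $g$ on all the concentric layers of $\Lambda$, and $\hat f$ vanishes on those of $\Lambda^*$. Unless $\Lambda$ is even unimodular, these are too many conditions. This is a Fourier uniqueness phenomenon of the kind studied in \cite{BHMRV,KNS}, and for irrational lattices we adapt the use of Wirtinger's inequality by Kulikov, Nazarov and Sodin \cite{KNS}. For rational lattices the gaps between the layers can be too large for that method. We use instead the signs of $g-f$ and $\hat f$, as in Landau's theorem on singularities of Laplace transforms.

\medskip\noindent The second statement is proved in Section \ref{secunimod}.

\begin{thm}\label{thm3}
If an even unimodular lattice $\Lambda$ satisfies $E_g(\Lambda)=\LP(g)$ for some admissible $g$, then it is isometric to $E_8$ or to the Leech lattice.
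\end{thm}

\noindent Here the layers have exactly the critical density, and the outcome depends on how many of them are empty. We bound this number by comparing $\theta_\Lambda$ with modular forms having nonnegative coefficients, which serve as dual solutions as in \cite{CT}. We then construct a summation formula, supported on the nonempty layers, which $f$ cannot satisfy.

\subsection{The BCC and FCC lattices}

\noindent In dimension $3$ our result is weaker, since we need a decay assumption.

\begin{thm}\label{thm4}
Let $\Lambda$ be the BCC or the FCC lattice of density one, and let $g$ be admissible. There is no auxiliary function $f$ with $\hat f(0)-f(0)=E_g(\Lambda)$ such that $g-f$ and $\hat f$ decay faster than every power.
\end{thm}

\noindent By \cite{LW3}, only these two lattices can minimize $\theta_\Lambda(\alpha)$ in $\R^3$. Hence, for every $\alpha>0$, the only lattices of dimension $d\ge3$ whose theta function is certified optimal by a Schwartz auxiliary function are $E_8$ and the Leech lattice.

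\medskip
\textbf{Structure of the paper.} In Section \ref{secaux} we prove the existence of optimal auxiliary functions and their first properties. In Section \ref{secradial} we pass to the variable $|x|^2/2$ and prove Theorems \ref{thm2} and \ref{thm4}. In Section \ref{secunimod} we prove Theorems \ref{thm3} and \ref{thm1}, and we state two open questions.

\section{Optimal auxiliary functions}\label{secaux}

\subsection{Preliminaries}

\noindent We write $\kappa=d/2$ and $e(z)=e^{2\pi iz}$. Radial functions are also regarded as functions of $t=|x|^2/2$, and we set
\[
D(\Lambda):=\{|p|^2/2:\ p\in\Lambda\setminus\{0\}\}.
\]
For $\Im\tau>0$ the Fourier transform of $e(\tau t)$ is $(i/\tau)^\kappa e(-t/\tau)$. These Gaussians span a dense subspace of the radial Schwartz space \cite[Sec. 2]{CKMRV}.

Fix a radial $\psi\in C_c^\infty(B_1)$ with $\psi\ge0$, $\hat\psi\ge0$ and $\int\psi=1$. For integrable $f$, the function
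\begin{equation}\label{moll}
f_\varepsilon:=\big(f*\varepsilon^{-d}\psi(\cdot/\varepsilon)\big)\,\hat\psi(\varepsilon\,\cdot),\qquad\text{with}\qquad \widehat{f_\varepsilon}=\big(\hat f\,\hat\psi(\varepsilon\,\cdot)\big)*\varepsilon^{-d}\psi(\cdot/\varepsilon),
\end{equation}
is a Schwartz function.

\begin{lemma}\label{lemdual}
Let $g$ be admissible.
\begin{enumerate}
\item The supremum defining $\LP(g)$ is attained.
\item Let $\mu,\mu^*$ be positive measures, supported away from $0$, whose mass in $B_R$ is $O(R^d)$. Assume that $\delta_0+\mu^*$ is the Fourier transform of $\delta_0+\mu$. Then every auxiliary function satisfies
\[
\hat f(0)-f(0)\le\int g\,d\mu-\int(g-f)\,d\mu-\int\hat f\,d\mu^*.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $s=f(0)=\|\hat f\|_1$, then $|f|\le s$ and $\hat f(0)\le\int\min(s,g)=o(s)$ as $s\to\infty$. So along a maximizing sequence $f_n(0)\le s$ for some fixed $s$. Since $f_n\le\min(s,g)$ and $\int f_n\ge0$, the sequence is bounded in $L^1\cap L^\infty$. Let $f$ be a weak limit in $L^2$. The integrals of the nonnegative functions $\hat f_n$ and $\min(s,g)-f_n$ are lower semicontinuous under this convergence. Hence $f$ is an auxiliary function and is optimal.

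For the second point, pair the two measures with $f_\varepsilon$ and $\widehat{f_\varepsilon}$. We have $\widehat{f_\varepsilon}\ge0$, and $f_\varepsilon(x)\le g(x/2)$ for $|x|\ge2\varepsilon$, where $g(\cdot/2)$ is $\mu$-integrable. Fatou's lemma gives $\hat f(0)+\int\hat f\,d\mu^*\le f(0)+\int f\,d\mu$.
\end{proof}

\subsection{Consequences of equality}\label{secequality}

\noindent From now on $\Lambda$ has density one, $d\ge3$, and $f$ is an auxiliary function such that
\begin{equation}\label{sharp}
\hat f(0)-f(0)=E_g(\Lambda).
\end{equation}
Let $\tilde g=\chi g$, where $\chi$ is a smooth radial function vanishing near $0$ and equal to $1$ beyond half the minimal length of $\Lambda$. We set
\[
u:=\tilde g-f,\qquad v:=\hat f.
\]
Then $v\ge0$, and $u\ge0$ wherever $\chi=1$. By Lemma \ref{lemdual} and the Poisson summation formula,
\begin{equation}\label{zeros}
u=0\ \text{ on }D(\Lambda),\qquad v=0\ \text{ on }D(\Lambda^*).
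\end{equation}
For $A>0$ let $g_A=\int_{(0,A]}e^{-\pi\alpha|x|^2}d\omega$. Admissibility gives $\int_{(0,A]}\alpha^{-\kappa}d\omega<\infty$. Away from $0$, the function $\widehat{g_A}$ is smooth and its derivatives have Gaussian decay. Moreover
\begin{equation}\label{split}
(\tilde g-g_A)\,e^{\pi B|x|^2}\ \text{ is a Schwartz function for every }B<A.
\end{equation}

\begin{lemma}\label{lemmoment}
The functions $|x|^2u$ and $|\xi|^2v$ are integrable. For almost every small $y\in\R^d$,
\begin{equation}\label{tiling}
\sum_{p\in\Lambda\setminus\{0\}}u(p+y)+\sum_{p\in\Lambda^*\setminus\{0\}}v(p+y)\le C|y|^2.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{zeros}, the $\Lambda$-periodization of $f$ and the $\Lambda^*$-periodization of $\hat u$ are almost everywhere equal to $\hat f(0)$ and $-f(0)$ respectively. The sums $\sum_{\Lambda}\tilde g(p+y)$ and $\sum_{\Lambda^*\setminus\{0\}}\hat{\tilde g}(p+y)$ are smooth and even near $y=0$. Using \eqref{sharp} and Poisson summation for $\tilde g$, we get
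\[
\sum_{p\in\Lambda\setminus\{0\}}u(p+y)+[f(0)-f(y)]=O(|y|^2),\qquad
\sum_{p\in\Lambda^*\setminus\{0\}}v(p+y)+[\hat u(0)-\hat u(y)]=O(|y|^2).
\]
Both sums are nonnegative. The brackets are the integrals of $v$ and of $u$ against $1-\cos(2\pi x\cdot y)$, so they are at least $-C|y|^2$. Hence all four terms are $O(|y|^2)$, and Fatou's lemma gives the second moments.
\end{proof}

\begin{lemma}\label{lemtype}
If $v\,e^{c|\xi|^2}$ is integrable for some $c>0$, then $u$ extends from large real $t$ to a nonzero holomorphic function of exponential type in a half-plane $\Re t\ge T$.
\end{lemma}
\begin{proof}
The function $r\mapsto\int v(\xi)\cos(2\pi r\xi_1)\,d\xi$ is even, entire and $O(e^{\pi^2|r|^2/c})$. So $f$ is entire of exponential type in $t$, while $g$ is holomorphic for $\Re t>0$ and bounded for $\Re t\ge T$. If $g-f$ vanished identically, then $v=\hat g$ would be positive everywhere, contrary to \eqref{zeros}.
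\end{proof}

\section{Reduction to the squared length}\label{secradial}

\subsection{Periodic sets of lengths}

\begin{defi}
A \emph{quadrature} for $D\subset\R$ is a periodic signed measure $m$ on $\R$, of mean one and consisting of finitely many atoms per period, whose positive atoms far enough to the right lie in $D$. Writing $m=\sum_ac_ae(at)$, we set
\[
\rho(m):=\min\{|a|:\ a\ne0,\ c_a\ne0\},\qquad\|m\|:=\sum_{a\ne0}|c_a|\,|a|^{-\kappa-2}.
\]
\end{defi}

\begin{prop}\label{proplandau}
Let $m,m^*$ be quadratures for $D(\Lambda),D(\Lambda^*)$ with $\rho(m)\rho(m^*)>1$. Assume that $\|m\|\,\|m^*\|<1$, or that all the moments of $u$ and $v$ are finite. Then \eqref{sharp} cannot hold.
\end{prop}

\noindent Both products are unchanged when $\Lambda,\Lambda^*$ are replaced by $c\Lambda,c^{-1}\Lambda^*$, so they can be computed at any scale.

\begin{proof}
Assume \eqref{sharp}. The density of $\Lambda$ is no longer needed, and after a dilation we have $\rho(m)=\rho(m^*)=:\rho>1$.

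\medskip\noindent\textbf{Step 1: }\textit{A functional equation and an inequality.}\\
For $\Im\tau>0$ let $U(\tau),V(\tau),G(\tau)$ be the integrals over $\R^d$ of $u,v,\tilde g$ against $e(\tau t)$, and let $G^*(\tau)=(i/\tau)^\kappa G(-1/\tau)$. Parseval's formula gives
\begin{equation}\label{funceq}
U(\tau)=G(\tau)-(i/\tau)^\kappa V(-1/\tau),\qquad V(\tau)=G^*(\tau)-(i/\tau)^\kappa U(-1/\tau).
\end{equation}
We claim that $G$ and $G^*$ extend holomorphically to $\Re\tau\ne0$ and are $O(|\tau|^{-\kappa})$ on each set $\{|\Re\tau|\ge\frac12,\ |\Im\tau|\le B\}$. By \eqref{split} and Parseval's formula, the contribution of $\tilde g-g_A$ to $G$ is holomorphic for $\Im\tau>-A$ and has this decay. The contribution of $g_A$ is $\int_{(0,A]}(\alpha-i\tau)^{-\kappa}d\omega$, which has this decay too and is bounded in the sectors $|\Im\tau|\le2B|\Re\tau|$. As $A$ is arbitrary, the claim follows for both functions. The situation is therefore symmetric in $u$ and $v$, and a star will denote the quantities attached to $v$.

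Let $M_k(y)=\int_{\R^d}|u|\,t^ke^{-2\pi yt}dx$. We integrate $u\,t^{\kappa-1+k}e^{-2\pi yt}\mathbf 1_{t>0}$ against $m$. Beyond some $T\ge1$, the positive atoms contribute zero and the negative atoms contribute nonpositive terms. The one-dimensional Poisson formula thus gives, for $y>0$,
\begin{equation}\label{key}
M_k(y)\le CT^k+(2\pi)^{-k}\sum_{a\ne0}|c_a|\,|U^{(k)}(a+iy)|,
\end{equation}
where $C$ is independent of $k$ and uniform for bounded $y$. The series converges by \eqref{funceq}, because the $c_a$ are bounded and $\kappa>1$.

\medskip\noindent\textbf{Step 2: }\textit{All the moments are finite.}\\
We may assume $\|m\|\,\|m^*\|<1$. Let $k\ge2$ and suppose that $M_{k-1}(0)$ and $M^*_{k-1}(0)$ are finite, which holds for $k=2$ by Lemma \ref{lemmoment}. When we differentiate \eqref{funceq} $k$ times, all terms except the one containing $V^{(k)}$ are $O(|\tau|^{-\kappa})$. Hence, for $0<y\le1$,
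\[
M_k(y)\le C_k+\sum_{a\ne0}|c_a|\,|a+iy|^{-\kappa-2k}M_k^*\big(y/|a+iy|^2\big).
\]
For $\delta>0$ the quantity $S_\delta=\sup_{0<y\le1}\min(1,y/\delta)M_k(y)$ is finite, since $yM_k(y)\le M_{k-1}(0)$. The last inequality gives $S_\delta\le C_k+\|m\|S^*_\delta$, because $2k-2\ge2$ and $|a|>1$. In the same way $S_\delta^*\le C_k+\|m^*\|S_\delta$. So $S_\delta$ and $S_\delta^*$ stay bounded as $\delta\to0$, and $M_k(0),M_k^*(0)$ are finite.

\medskip\noindent\textbf{Step 3: }\textit{An exponential moment is finite.}\\
Let $s_k=(2\pi)^kM_k(0)/k!$. The Taylor series of $(i/\tau)^\kappa V(-1/\tau)$ in $z=\tau-a$ is majorized, coefficient by coefficient, by the formal series
\[
(|a|-z)^{-\kappa}\sum_{j\ge0}s_j^*\Big(\frac{z}{|a|(|a|-z)}\Big)^j .
\]
The $k$-th Taylor coefficient of $G$ at $a$ is $O(2^k|a|^{-\kappa})$. Fix $z\in(0,\frac14)$ with $\lambda:=\rho(\rho-z)>1$. Then fix $j_0$ such that $\lambda^{-j_0}\sum_{a\neq0}|c_a|(|a|-z)^{-\kappa}\le\frac12$ for both quadratures. Letting $y\to0$ in \eqref{key} and summing over $k$, we get
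\[
\sum_{k=j_0}^n(s_k+s_k^*)z^k\le C+\frac12\sum_{j=j_0}^n(s_j+s_j^*)z^j,
\]
with $C$ independent of $n$. Therefore
\[
Y:=\sup\{y:\ (|u|+v)\,e^{2\pi yt}\in L^1(\R^d)\}>0 .
\]

\medskip\noindent\textbf{Step 4: }\textit{Conclusion.}\\
Suppose that $Y<\infty$. For $0<y<Y$, \eqref{funceq} shows that $U$ is integrable on the line $\Im\tau=-y$, so that $u\,t^{\kappa-1}e^{2\pi yt}$ is bounded. Thus \eqref{key} remains valid with $-y$ in place of $y$. Choose $\delta\in(0,\frac12)$ with $(Y+\delta)/(\rho-\delta)^2<Y$. For $|a|\ge\rho$ and $|\tau-(a-iy)|\le\delta$ we have
\[
\Im(-1/\tau)\ge-\frac{Y+\delta}{(\rho-\delta)^2}>-Y .
\]
So the right-hand sides of \eqref{funceq} are holomorphic and $O(|a|^{-\kappa})$ on these discs. Cauchy's estimates and \eqref{key} give $(2\pi)^kM_k(-y)/k!\le C\delta^{-k}$ for all $y\in(0,Y)$, and the same holds for $M_k^*$. Summing against $(\delta/2)^k$ we find $Y\ge Y+\delta/2$, which is absurd.

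Hence $Y=\infty$. By Lemma \ref{lemtype}, the function $t\mapsto\int_t^\infty u$ is nonzero and of exponential type in a half-plane. It decays faster than every exponential on the real axis, which contradicts the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{Lengths of rational lattices}

\noindent We call a lattice \emph{rational} if a dilate of it has integer inner products. We use the Jordan decomposition over $\Z_p$ and Tartakowsky's theorem \cite{Cassels}: a positive definite integral form in at least $5$ variables represents every large integer which it represents over every $\Z_p$.

\begin{lemma}\label{lemarith}
Let $d\ge5$, and let $\Lambda$ be a rational lattice no dilate of which is even unimodular. After dilating $\Lambda$ and possibly exchanging it with its dual, there are $t_0,t_1\in\R$ and $\varphi\in[\frac\pi4,\frac\pi2]$ with the following property. The set $D(\Lambda)$ contains all large elements of both progressions $t_0\pm\frac{\varphi}{2\pi}+\Z$, and $D(\Lambda^*)$ contains all large elements of $t_1+\Z$.
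\end{lemma}
\begin{proof}
In this proof $p$ is a prime, $L=\Lambda\otimes\Z_p$, and $L$ \emph{represents} the numbers $x\cdot x$ with $x\in L$. Put $\bar p=p$ for odd $p$ and $\bar p=4$ for $p=2$. We say that $L$ is \emph{good} if it represents a whole coset of $2\Z_p$. We say that it is \emph{very good} if it represents more than $p/2$ such cosets lying in one coset of $2\bar p^{-1}\Z_p$.

We claim that, after multiplying the form by a power of $p$, both $L$ and $L^*$ are good, and that one of them is very good unless $L$ is even unimodular. The lemma follows from the claim. Indeed, no rescaling is needed at almost all primes, so we can rescale at all primes at once. By hypothesis, at some $p$ one of the two lattices, say $L$, is very good. By Tartakowsky's theorem, $D(\Lambda^*)$ contains the large elements of a coset of $\Z$. Likewise $D(\Lambda)$ contains the large elements of $t+j/\bar p+\Z$, for some $t$ and more than $p/2$ residues $j$ modulo $\bar p$. For odd $p$ two of these residues differ by $(p-1)/2$, and for $p=2$ two of them differ by $1$ or $2$. The corresponding progressions are at a distance between $\frac14$ and $\frac12$.

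To prove the claim, write $L$ as an orthogonal sum of unimodular lattices scaled by powers $p^{e}$. We list the exponents with multiplicity as $e_1\le\dots\le e_d$ and rescale so that $e_3=0$. The exponents of $L^*$ are the $-e_i$. Let $r_-,r_0,r_+$ be the numbers of negative, zero and positive exponents. We only use the symmetric conditions
\[
r_-+r_0\ge3,\qquad r_++r_0\ge3,\qquad r_-+r_0+r_+\ge5.
\]

\medskip\noindent\textbf{Step 1: }\textit{Odd primes.}\\
Here $L$ is a sum of lattices of rank one, which we call lines. A line of exponent $\le-2$ represents a coset of $p^{-1}\Z_p$. One line of exponent $-1$ represents $(p-1)/2$ nonzero classes of $p^{-1}\Z_p/\Z_p$, and two such lines represent all $p-1$. Three lines of exponent $0$ represent $\Z_p$. Thus $L$ is good, and it is very good if $r_-\ge2$, or if $r_-=1$ and $r_0\ge3$. If neither $L$ nor $L^*$ is very good, then $r_\pm\le1$, hence $r_0\ge3$, hence $r_\pm=0$.

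\medskip\noindent\textbf{Step 2: }\textit{Criteria for $p=2$.}\\
Each Jordan component is a sum of lines or a sum of scaled even unimodular planes. A line of exponent $e$ represents a coset of $2^{e+3}\Z_2$, and some number of each valuation $e,e+2,\dots$. A plane of exponent $e$ represents all numbers of valuation $e+1,e+3,\dots$. So lines of exponent $\le-2$ and planes of exponent $\le-1$ are good.

A coset of $4\Z_2$ is represented by a line of exponent $-1$, by a plane of exponent $0$, and by two lines of exponent $0$. Two numbers whose difference has valuation $1$ are represented by a line of exponent $\pm1$, by a plane of exponent $0$, and by two lines of exponent $0$. For the last case, consider $0,b,c,b+c$ with $b,c$ units. The orthogonal sum of a lattice from the first list and one from the second is good. This gives the first of the following criteria.
\begin{enumerate}
\item[(a)] $L$ is good if $r_-\ge2$, or if $r_-\ge1$ and $r_-+r_0\ge3$, or if $r_0\ge4$.
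\item[(b)] The orthogonal sum of a good lattice and of a line of exponent $\le0$, or of a plane of exponent $<0$, is very good. Indeed the second summand represents a number of valuation $-1$ or $0$.
\item[(c)] $L$ is very good if $r_-\ge2$ and $r_-+r_0\ge3$.
\end{enumerate}
Criterion (c) follows from (a) and (b), unless the nonpositive exponents come from one plane of exponent $e<0$ and from planes of exponent $0$. In that case, if $e\le-2$ the first plane represents a coset of $\Z_2$, and if $e=-1$ the planes together represent $\Z_2$.

\medskip\noindent\textbf{Step 3: }\textit{The claim for $p=2$.}\\
Suppose first that $r_\pm\le1$. Then $r_0\ge3$, and both lattices are good by (a). If $r_-=1$, apply (b) to the line of negative exponent when $r_0\ge4$, and to a line of exponent $0$ when $r_0=3$. The case $r_+=1$ is symmetric. If $r_\pm=0$ and $L$ is not even, then $L$ is a sum of at least five lines and (b) applies again.

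By symmetry there remains the case $r_+\ge2$. Then $L^*$ is very good by (c), and $L$ is good by (a) unless $r_-=0$ and $r_0=3$. In that case $L$ is still good if it has a line of exponent $1$. If it has none, we divide the form by $2$, after which $L$ is very good by (c). The new $L^*$ has three lines of exponent $1$, and either a plane of exponent $0$ or two negative exponents. So it is good.
\end{proof}

\subsection{Irrational lattices}

\noindent G\"otze \cite{Gotze} proved that if $d\ge5$ and $\Lambda$ is not rational, then the gaps between consecutive elements of $D(\Lambda)$ tend to zero. The same then holds for $D(\Lambda^*)$.

\begin{prop}\label{propirr}
If the gaps of $D(\Lambda)$ and $D(\Lambda^*)$ tend to zero, then \eqref{sharp} cannot hold.
\end{prop}
\begin{proof}
Let $w=g_1-f$, where $g_1$ is $g_A$ with $A=1$. The functions $w$ and $\hat w$ are bounded and have finite second moments, so both lie in $H^1$. By \eqref{zeros}, $w+(g-g_1)$ vanishes on $D(\Lambda)$ and $\hat w-\widehat{g_1}$ vanishes on $D(\Lambda^*)$. Here $g-g_1$, $\widehat{g_1}$ and their gradients have Gaussian decay. Let $I(R)$ and $I^*(R)$ be the $L^2$ norms of $|x|w$ and $|\xi|\hat w$ outside $B_R$. We write $\mathcal E$ for any term which is $O(e^{-cR^2})$ with $c>0$.

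Let $\phi=\mathbf 1_{|x|>R}*e^{-\pi|x|^2}$. For large $R$ we have $\phi\ge\frac12$ outside $B_{2R}$ and $\phi+|\nabla\phi|=\mathcal E$ on $B_{R/2}$, while $\phi$ and $\nabla\phi$ are bounded uniformly in $R$. Fix $\varepsilon>0$. We apply Wirtinger's inequality to $\phi\,(w+g-g_1)$ between consecutive layers of $\Lambda$, and then Plancherel's formula. For large $R$ this gives
\[
\||x|\phi w\|_2\le\frac{\varepsilon}{2\pi}\|\nabla(\phi w)\|_2+\mathcal E\le5\varepsilon R\|\phi w\|_2+\varepsilon\big\||\xi|\widehat{\phi w}\big\|_{L^2(|\xi|>5R)}+\mathcal E.
\]
For small $\varepsilon$ the first term on the right is absorbed by the left-hand side, up to $\mathcal E$. In the second term, the frequencies of $w$ in $B_{4R}$ contribute $\mathcal E$, since $|\widehat{1-\phi}|\le|B_R|e^{-\pi|\xi|^2}$. The other frequencies contribute at most $C\varepsilon I^*(4R)$. Thus $I(2R)\le\frac12I^*(4R)+\mathcal E$, and symmetrically. By iteration, $I(R)+I^*(R)=\mathcal E$.

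Hence Lemma \ref{lemtype} applies. By Carleman's formula, the real zeros $t_j>T$ of $u$ satisfy $\sum_{t_j\le R}1/t_j=O(\log R)$. This is impossible when their gaps tend to zero.
\end{proof}

\subsection{Proof of Theorems \ref{thm2} and \ref{thm4}}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{lemdual} there is an $f$ satisfying \eqref{sharp}. Let $d\ge5$. By Proposition \ref{propirr}, $\Lambda$ is rational. If it is not even unimodular, Lemma \ref{lemarith} provides the quadratures
\[
m=\frac1{1-\cos\varphi}\sum_{t\in t_0+\Z}\Big(\tfrac12\delta_{t+\varphi/2\pi}+\tfrac12\delta_{t-\varphi/2\pi}-\cos\varphi\;\delta_t\Big),\qquad m^*=\sum_{t\in t_1+\Z}\delta_t .
\]
The coefficients of $m$ satisfy $|c_j|=|\cos j\varphi-\cos\varphi|/(1-\cos\varphi)$. So $c_{\pm1}=0$ and $\rho(m)\rho(m^*)=2$. Since $0\le\cos\varphi\le1/\sqrt2$, we have
\[
|c_2|=1+2\cos\varphi\le2.42,\qquad|c_3|=4\cos\varphi\,(1+\cos\varphi)\le4.83,\qquad|c_j|\le5.83 .
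\]
As $\kappa+2\ge9/2$, it follows that
\[
\|m\|\,\|m^*\|\le4\,\zeta(9/2)\Big(\frac{2.42}{2^{9/2}}+\frac{4.83}{3^{9/2}}+\sum_{j\ge4}\frac{5.83}{j^{9/2}}\Big)\le4\cdot1.06\cdot0.17<1 .
\]
This contradicts Proposition \ref{proplandau}.

If $d=4$, then $\Lambda$ minimizes $E_g$ among lattices, so it is a dilate of $D_4$ by \cite[Thm. 1.1]{LW4}. By the four-square theorem, $D(D_4)$ contains all positive integers and $D(D_4^*)$ all positive elements of $\frac12\Z$. The Dirac combs of mean one on $\Z$ and $\frac12\Z$ satisfy $\rho(m)\rho(m^*)=2$ and $\|m\|\,\|m^*\|=\zeta(4)^2/4<1$. We reach the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
A set containing $n$ distinct progressions of difference $h$ has a quadrature with $\rho\ge n/h$. To see this, consider the convex cone of $h$-periodic finitely atomic measures whose positive atoms lie on these progressions. Map it to $\R^{2n-1}$ by taking the Fourier coefficients of order less than $n$. If this map were not onto, some nonzero nonnegative trigonometric polynomial of degree less than $n$ would have $n$ double zeros in a period, which is impossible.

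Up to dilation, FCC is $D_3$ and BCC is its dual $D_3^*=\Z^3\cup(\Z+\frac12)^3$. By the three-square theorem, $D(D_3)$ contains the positive integers congruent to $1,2,3,4,5,7$ modulo $8$. Similarly $D(D_3^*)$ contains $k/8$ for all positive $k\equiv3,4,8,11$ modulo $16$. So there are quadratures with $\rho(m)\rho(m^*)\ge\frac68\cdot\frac42>1$, and Proposition \ref{proplandau} applies.
\end{proof}

\section{Even unimodular lattices}\label{secunimod}

\noindent In this section $\kappa=4\nu$ with $\nu$ an integer, and $q=e(\tau)$. We use the standard notation $\eta,\Delta,j$, we write $\mathbf E_\kappa$ for the Eisenstein series with constant term $1$, and we refer to \cite{CS} for theta series.

\subsection{Modular forms with nonnegative coefficients}

\noindent For $N\in\{1,2\}$ let $\mathcal M_N$ be the space of modular forms of weight $\kappa$ on $\Gamma_0(N)$ such that $F(-1/N\tau)=(\sqrt N\tau)^\kappa F(\tau)$. Suppose that $F=1+\sum_{k\geq1} a_kq^k\in\mathcal M_N$ has nonnegative coefficients. Let $\mu$ be the radial measure with mass $a_k$ on the sphere $t=k/\sqrt N$. By the density of Gaussians, $\delta_0+\mu$ is its own Fourier transform, and Lemma \ref{lemdual} gives
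\begin{equation}\label{dualform}
\LP(g)\le\int\big(F(i\alpha/\sqrt N)-1\big)\,d\omega(\alpha).
\end{equation}

The following notation depends on $N$. Let $s=(N+1)/6$, $\sigma=s\nu$ and $\ell=\lfloor\sigma\rfloor$, so that $\sigma=\kappa/12$ for $N=1$ and $\sigma=\kappa/8$ for $N=2$. The space $\mathcal M_N$ has a basis
\[
F_n=q^n+\sum_{k>\ell}F_n(k)q^k,\qquad0\le n\le\ell .
\]
It contains the Eisenstein series
\[
\mathbf E_{\kappa,N}(\tau):=\frac{\mathbf E_\kappa(\tau)+N^{\kappa/2}\mathbf E_\kappa(N\tau)}{1+N^{\kappa/2}}=1+\sum_{k\ge1}b_kq^k .
\]
For $\kappa\ge12$ we have $c_Nk^{\kappa-1}\le b_k\le1.01\,c_Nk^{\kappa-1}$, where $c_1=(2\pi)^\kappa/(\Gamma(\kappa)\zeta(\kappa))$ and $c_2=c_1/(1+2^{\kappa/2})$. Finally set
\[
H=\eta(\tau)^4\eta(N\tau)^4,\qquad\beta(x)=\prod_{r\ge1}\frac1{(1-x^r)(1-x^{Nr})},\qquad H^{-\nu}=q^{-\sigma}\beta(q)^\kappa=\sum_{r\ge0}p_rq^{r-\sigma}.
\]
Related coefficient bounds for $N=1$ were obtained by Jenkins and Rouse \cite{JR} by a different method.

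\begin{lemma}\label{lemfaber}
Let $\gamma=\mathbf E_{4,N}/H$, $y=\Im\tau$ and $J=\gamma(iy)^{1/s}$. For $0\le n\le\ell$,
\begin{equation}\label{faber}
\frac{F_n}{H^\nu}(iy)\ge\sum_{r=0}^{\ell-n}p_re^{2\pi y(\sigma-n-r)}>0,\qquad\Big|\frac{F_n}{H^\nu}(\tau)\Big|\le J^{\sigma-n}\beta(1/J)^\kappa .
\end{equation}
For $1\le n\le\ell<k$,
\begin{align}
|F_n(k)|&\le e^{2\pi(k-n)}K_1^{\sigma-n}e^{\varepsilon_1\kappa},\label{cauchy}\\
|F_n(k)|&\le(k/n)^{\kappa/2}K_2^{\sigma-n}e^{\varepsilon_2\kappa},\label{hecke}
\end{align}
where $(K_1,\varepsilon_1,K_2,\varepsilon_2)$ is $(3.23,\frac1{200},10.1,\frac1{100})$ for $N=1$ and $(1.22,\frac1{290},28.1,\frac1{20})$ for $N=2$.
\end{lemma}
\begin{proof}
In the variable $w=q^s$ we have $\gamma=w^{-1}+\sum_{r\ge1}\gamma_rw^r$ with $\gamma_r\ge0$. Let $\Phi_l=w^{-l}+O(w)$ be the Faber polynomials in $\gamma$, with $\Phi_0=1$. Their expansions in $w$ have nonnegative coefficients, because
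\[
\sum_{l\ge1}(\Phi_l-w^{-l})\frac{z^l}l=-\log\Big(1-zw\sum_{r\ge1}\gamma_r\frac{z^r-w^r}{z-w}\Big).
\]
Also $\gamma^l-\Phi_l$ is a nonnegative combination of $\Phi_0,\dots,\Phi_{l-1}$. Hence $\Phi_l(iy)\ge e^{2\pi sly}$ and $|\Phi_l(\tau)|\le\Phi_l(iy)\le J^{sl}$. Comparing expansions, we find
\[
F_n=H^\nu\sum_{r=0}^{\ell-n}p_r\,\Phi_{(\sigma-n-r)/s},
\]
which proves \eqref{faber}. In particular
\[
|F_n/q^n|\le(J|q|)^{\sigma-n}\big(\beta(|q|)\,\beta(1/J)\big)^\kappa .
\]
For $N=1$ we have $J=j(iy)$, which equals $1728$ at $y=1$ and lies in $[2309,2310]$ at $y_0=\sqrt3/2$. For $N=2$ we have $J=648$ at $y=1$ and at $y_0=1/2$. Cauchy's estimate at $y=1$ gives \eqref{cauchy}.

By the maximum principle, $|F_n|\le K_2^{\sigma-n}e^{\varepsilon_2\kappa}e^{-2\pi ny}$ for $y\ge y_0$. This region contains a fundamental domain for the invariance group of $y^{\kappa/2}|F_n|$. So $y^{\kappa/2}|F_n|\le K_2^{\sigma-n}e^{\varepsilon_2\kappa}(\kappa/4\pi en)^{\kappa/2}$ everywhere. Cauchy's estimate at $y=\kappa/4\pi k$ gives \eqref{hecke}.
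\end{proof}

\begin{lemma}\label{lemlevel2}
If $\kappa\ge960$, there is a form $\Psi=1+\sum_{k>0.12\kappa}\Psi_kq^k\in\mathcal M_2$ with $0\le\Psi_k\le2c_2k^{\kappa-1}$, such that $\Psi\le\mathbf E_{\kappa,2}$ on the imaginary axis.
\end{lemma}
\begin{proof}
Take $N=2$ and $\Psi=\mathbf E_{\kappa,2}-\sum_{1\le n\le0.12\kappa}b_nF_n$. The last assertion follows from \eqref{faber}. It suffices to show that $\sum_nb_n|F_n(k)|/(c_2k^{\kappa-1})\le\frac12$ for $k=x\sigma$ with $x>1$. Note that $\sigma\ge120$, that $h=\sigma-n\ge0.04\sigma$, and that $n/\sigma\le e^{-h/\sigma}$.

For $x\le\frac32$ we have $2\pi(x-1)\le7.9\log x$. So \eqref{cauchy} bounds the sum by
\[
1.01\,e^{\kappa/290}\sum_h\big(1.22\,e^{2\pi-7.9}\big)^h\le1.35\,e^{0.028\sigma-0.056\sigma}<\tfrac12 .
\]
For $x\ge\frac32$, \eqref{hecke} bounds it by $1.01\,e^{0.4\sigma}(3/2)^{-3.9\sigma}\sum_h(28.1\,e^{-3.9})^h<\frac12$.
\end{proof}

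\noindent From now on the notation refers to $N=1$. The form $F_0=\mathbf E_\kappa-\sum_{n=1}^\ell b_nF_n$ is the extremal theta series.

\begin{lemma}\label{lemcompare}
If $\kappa\ge960$, then $\Psi(i\alpha/\sqrt2)-F_0(i\alpha)\le e^{0.36\kappa}H^\nu(i\alpha)$ for all $\alpha>0$.
\end{lemma}
\begin{proof}
Both sides transform in the same way under $\alpha\mapsto1/\alpha$, so we may assume $\alpha\ge1$. We use $\log(\pi e/6)=0.35297\ldots$

Let $\alpha\ge6/\pi$. The numbers $t=k/\sqrt2$ with $k>0.12\kappa$ exceed $\sigma+1/\sqrt2$, and $t^{\kappa-1}e^{-12t}$ decreases for $t\ge\sigma$. Comparing the sum with an integral,
\[
\Psi(i\alpha/\sqrt2)-1\le\frac{2(2\pi)^\kappa}{\Gamma(\kappa)}e^{-2\pi\alpha\sigma}\int_0^\infty t^{\kappa-1}e^{-12(t-\sigma)}dt=2(\pi e/6)^\kappa e^{-2\pi\alpha\sigma}.
\]
On the other hand, \eqref{faber} gives
\[
\frac{1-F_0}{H^\nu}(i\alpha)\le\sum_{r>\ell}p_re^{-2\pi\alpha(r-\sigma)}\le H^{-\nu}(i\pi/6)=(\pi e/6)^\kappa\beta(e^{-12})^\kappa .
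\]
Since $e^{-2\pi\alpha\sigma}\le\beta(e^{-12})^\kappa H^\nu(i\alpha)$ and $3(\pi e/6)^\kappa\beta(e^{-12})^\kappa\le e^{0.36\kappa}$, the inequality follows.

Let $1\le\alpha\le6/\pi$. The defining series of $\mathbf E_\kappa$ gives $|\mathbf E_\kappa(iy)-1-y^{-\kappa}|\le3(1+y^2)^{-\kappa/2}$ for $\frac12\le y\le3$. Therefore
\[
\Psi(i\alpha/\sqrt2)-\mathbf E_\kappa(i\alpha)\le9(1+\alpha^2)^{-\kappa/2}\le9e^{\kappa/4}H^\nu(i\alpha).
\]
Moreover $1728\le J\le e^{12.005}$, so that $(n/\sigma)^{\kappa-1}J^{\sigma-n}\le e^{1+0.005\sigma}$. By \eqref{faber} and Stirling's formula,
\[
\frac{\mathbf E_\kappa-F_0}{H^\nu}(i\alpha)\le1.01\,c_1\sigma^\kappa e^{1+0.005\sigma}\beta(1/1728)^\kappa\le1.1\sqrt\kappa\,e^{0.355\kappa}.
\]
Finally $9e^{\kappa/4}+1.1\sqrt\kappa\,e^{0.355\kappa}\le e^{0.36\kappa}$ for $\kappa\ge960$.
\end{proof}

\subsection{Nonempty layers}

\begin{prop}\label{proplayers}
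Let $\Lambda$ be even unimodular with $E_g(\Lambda)=\LP(g)$, and let $a_k$ be the number of its vectors of squared length $2k$.
\begin{enumerate}
\item If $\kappa<960$, then $a_k=0$ for $1\le k\le\ell$ and $a_k>0$ for $k>\ell$.
\item If $\kappa\ge960$, then $a_k>0$ for $k\ge5\sigma/4$.
\end{enumerate}
\end{prop}
\begin{proof}
The theta series of $\Lambda$ is
\begin{equation}\label{theta}
F_0+\sum_{n=1}^\ell a_nF_n=\mathbf E_\kappa+\sum_{n=1}^\ell(a_n-b_n)F_n .
\end{equation}
The case $\ell=0$ is clear, so let $\ell\ge1$. We have $\sigma-\ell\le\frac23$ and $(n/\ell)^{\kappa/2-1}\le e^{-5(\ell-n)}$. Hence \eqref{hecke} gives, for $k>\ell$,
\begin{equation}\label{eis}
\frac1{b_k}\sum_{n=1}^\ell b_n|F_n(k)|\le5.1\,e^{\kappa/100}(\ell/k)^{\kappa/2-1}.
\end{equation}

\medskip\noindent\textbf{Step 1: }\textit{The case $\kappa<960$.}\\
For $k\ge\ell+2$ we have $\log(k/\ell)\ge2/(\ell+1)$. So the logarithm of the right-hand side of \eqref{eis} is at most $0.12\ell+14/(\ell+1)-10.2$, which is negative for $1\le\ell<80$. Thus $F_0(k)>0$ for $k\ge\ell+2$, and $F_0(\ell+1)>0$ by a theorem of Siegel \cite{Siegel}. We may therefore apply \eqref{dualform} to $F_0$. As $F_n(i\alpha)>0$, \eqref{theta} forces $a_1=\dots=a_\ell=0$, and the theta series is $F_0$.

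\medskip\noindent\textbf{Step 2: }\textit{The case $\kappa\ge960$.}\\
By \eqref{faber} and the symmetry $\alpha\mapsto1/\alpha$, we have $F_n(i\alpha)\ge e^{2\pi(\sigma-n)}H^\nu(i\alpha)$ for all $\alpha>0$. Applying \eqref{dualform} to $\Psi$ and using Lemma \ref{lemcompare}, we get
\[
\sum_{n=1}^\ell a_ne^{2\pi(\sigma-n)}\le e^{4.32\sigma}.
\]
Since the $a_n$ are integers, they vanish unless $z:=1-n/\sigma\le0.69$.

Write $k=x\sigma$ with $x\ge\frac54$, and recall that $\sigma\ge80$. The right-hand side of \eqref{eis} is then less than $\frac14$. By Stirling's formula $b_k\ge e^{4.235\sigma}x^{12\sigma}/k$. For $x\le\frac52$, \eqref{cauchy} gives
\[
\frac1{b_k}\sum_{n=1}^\ell a_n|F_n(k)|\le k\,e^{\sigma(0.96+2\pi(x-1)-12\log x)}\le\tfrac52\sigma e^{-0.14\sigma}<\tfrac14,
\]
where the convex exponent is checked at $x=\frac54$ and $x=\frac52$. For $x\ge\frac52$ we use \eqref{hecke}, together with $10.1\,e^{-2\pi}\le e^{-3.97}$ and the inequality $-6\log(1-z)-3.97z\le4.3$ on $[0,0.69]$. This bounds the same quantity by $k\,e^{\sigma(4.51-6\log x)}<\frac14$. In both cases \eqref{theta} gives $a_k\ge b_k/2$.
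\end{proof}

\subsection{Summation formulas with derivatives}

\noindent Logarithms of Jacobi theta functions were used in \cite{CKMRV}, and in general dimensions divisible by $4$ in \cite{FGH}, to build Fourier eigenfunctions with double zeros. We use them to build linear relations between values and derivatives. The main point is to control the sign of the result.

\begin{defi}\label{defobs}
An \emph{obstruction} of weight $\kappa$ and order $k_0\ge1$ is a function
\[
F(\tau)=\sum_{k\ge k_0}(A_k+2\pi i\tau B_k)q^k,\qquad A_k,B_k\in\R,\qquad|A_k|+|B_k|=O(k^{\kappa-1}),
\]
such that $F(-1/\tau)=\tau^\kappa F(\tau)$ and $F(i\alpha)>0$ for all $\alpha>0$.
\end{defi}

\begin{prop}\label{propobs}
There are obstructions with $(\kappa,k_0)=(16,2)$, $(24,3)$ and $(36n+8,4n+1)$ for every $n\ge0$. Multiplying them by $\Delta^a\mathbf E_4^b$ gives obstructions of weight $\kappa+12a+4b$ and order $k_0+a$.
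\end{prop}
\begin{proof}
Let $X=\theta_2^4$, $Y=\theta_4^4$ and $Z=-\theta_3^4$, viewed as functions of $\tau$. Then $X+Y+Z=0$, $XYZ=-16\eta^{12}$ and $4\mathbf E_4=(Y-Z)^2+3X^2$. In weight $2$, the maps $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$ send $(X,Y,Z)$ to $-(X,Z,Y)$ and $-(Y,X,Z)$ respectively. Put $n=0$ in the first two cases, so that $k_0=\ell+n+1$ in all three.

\medskip\noindent\textbf{Step 1: }\textit{A cusp form of constant sign.}\\
In the three cases respectively, let
\[
\Omega=X^3(5\mathbf E_4-3X^2),\qquad\mathbf E_4X^5(7\mathbf E_4-5X^2),\qquad X^{2r+1}\int_{-1}^1(1-x^2)^r(Y-Z+xX)^rdx,
\]
where $r=4n$. The sum of $\Omega$ over the cyclic permutations of $X,Y,Z$ is zero. In the first two cases this holds because $X^l+Y^l+Z^l=l\,XYZ\,\mathbf E_4^{(l-3)/2}$ for $l=3,5,7$. In the third case, consider the monic cubic with roots $(Y-Z)/3$, $(Z-X)/3$, $(X-Y)/3$. Then $\Omega$ is a constant times the integral of its $r$-th power between the last two roots, and the three such integrals add up to zero.

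The cusp form $P_0=XYZ\,\Omega$ is $1$-periodic and $O(q^{k_0})$. It has real coefficients and weight $\kappa-12n$. We claim that it has no zero on the half-line $\Gamma=\{\frac12+iy:\ y>\sqrt3/2\}$. There $X$ is imaginary and nonzero, $Y-Z$ is real, and $\mathbf E_4>0$. This settles the first two cases.

In the third case we may assume $r>0$. By Laplace's formula, the integral is a nonzero multiple of the Gegenbauer polynomial $C_r^{(r+1)}$ at the point $|Y-Z|/\sqrt{(Y-Z)^2+|X|^2}$. This point exceeds $\sqrt3/2$ because $\mathbf E_4>0$. The zeros of $C_r^{(r+1)}$ are the eigenvalues of the Jacobi matrix with zero diagonal and off-diagonal entries
\[
\frac12\Big(1-\frac{r(r+1)}{(r+l)(r+l+1)}\Big)^{1/2}<\frac{\sqrt3}4,\qquad1\le l<r .
\]
They are therefore smaller than $\sqrt3/2$, and the claim follows.

\medskip\noindent\textbf{Step 2: }\textit{Construction of $F$.}\\
Given a real polynomial $R$ of degree at most $n$, let $P=P_0\,\Delta^nR(j)$, viewed as a polynomial $P(X,Y,Z)$. Given also $Q\in\mathcal M_1$ with real coefficients, set
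\[
F=P(X,Y,Z)\log\theta_2^4+P(Y,Z,X)\log\theta_4^4+P(Z,X,Y)\log\theta_3^4+Q,
\]
with the logarithms real on the imaginary axis. Under $\tau\mapsto-1/\tau$ the first two logarithms are exchanged, and all three increase by $2\log(\tau/i)$. Since the cyclic sum of $P$ vanishes, $F(-1/\tau)=\tau^\kappa F(\tau)$. Similarly $F(\tau+1)=F(\tau)+\pi iP(\tau)$, and $F-\pi i\tau P$ is a real power series in $q$.

The pair $(R,Q)$ depends on $n+\ell+2=k_0+1$ parameters. So some nonzero choice makes this series $O(q^{k_0})$. Then $Q$ is a cusp form, and $R\ne0$ because $k_0>\ell$. Cusp forms are $O(y^{-\kappa/2})$ and the logarithms are $O(y^{-2})$ as $y=\Im\tau\to0$. Hence $|A_k|+|B_k|=O(k^{\kappa/2+2})=O(k^{\kappa-1})$. The same argument applies after multiplication by $\Delta^a\mathbf E_4^b$.

\medskip\noindent\textbf{Step 3: }\textit{The sign of $F$.}\\
Write $\kappa=12\ell+4b$ with $b\le2$, and let $W=\Delta^\ell\mathbf E_4^b$. The function $R(j)F/W$ is invariant under $\tau\mapsto-1/\tau$. On the standard fundamental domain it thus defines a holomorphic function of $j\in\mathbb C\setminus(-\infty,0]$. This function is $O(|j|^{-2/3})$ at $0$, and it is $O(|j|^{-1}\log|j|)$ at infinity because $k_0-\ell=n+1$. Its jump across the cut $j(\Gamma)=(-\infty,0)$ is $\pm\pi iR^2P_0\Delta^n/W$. By Cauchy's formula,
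\[
R(j)\,\frac FW=\pm\frac12\int_{-\infty}^0\frac{R(x)^2\,(P_0\Delta^n/W)(x)}{j-x}\,dx .
\]
By Step 1 the integrand has constant sign when $j>0$. Thus $F(i\alpha)\ne0$ for $\alpha\ge1$, and hence for all $\alpha>0$. So $F$ or $-F$ is an obstruction.
\end{proof}

\begin{lemma}\label{lemobs}
Let $\Lambda$ be even unimodular with $a_k>0$ for all $k\ge k_0$. If there is an obstruction of weight $\kappa$ and order $k_0$, then \eqref{sharp} cannot hold.
\end{lemma}
\begin{proof}
For radial $\phi$ let $\mathcal L(\phi)=\sum_{k\ge k_0}(A_k\phi(k)+B_k\phi'(k))$, where the variable is $t$. Then $\mathcal L(e(\tau t))=F(\tau)$. So $\mathcal L(\phi)=\mathcal L(\hat\phi)$ for Gaussians, and hence for all radial Schwartz functions. The Eisenstein part of \eqref{theta} dominates for large $k$, so $a_k\ge ck^{\kappa-1}$ for all $k\ge k_0$. Therefore
\[
|\mathcal L(\phi)|\le C\sum_{p\in\Lambda\setminus\{0\}}\big(|\phi(p)|+|\nabla\phi(p)|\big).
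\]
Assume \eqref{sharp} and take $\phi=f_\varepsilon=\tilde g_\varepsilon-u_\varepsilon$ as in \eqref{moll}. By \eqref{tiling}, both $\mathcal L(u_\varepsilon)$ and $\mathcal L(\widehat{f_\varepsilon})$ are $O(\varepsilon^{-1}\varepsilon^2)$. Since $|\nabla g(x)|\le Cg(x/2)$ away from $0$, dominated convergence gives $\mathcal L(\tilde g_\varepsilon)\to\mathcal L(g)$. Hence $0=\mathcal L(g)=\int F(i\alpha)\,d\omega(\alpha)>0$, which is absurd.
\end{proof}

\subsection{Proof of Theorems \ref{thm3} and \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm3}]
If $\kappa\ge960$, take $n=\lfloor(\kappa-8)/36\rfloor$ in Proposition \ref{propobs} and multiply by a power of $\mathbf E_4$. This gives an obstruction of weight $\kappa$ and order $4n+1\ge(\kappa-31)/9\ge5\sigma/4$.

If $\kappa<960$ and $\kappa\ne4,12$, multiply one of the obstructions with $(\kappa,k_0)=(8,1)$, $(16,2)$, $(24,3)$ by a power of $\Delta$. This gives an obstruction of weight $\kappa$ and order $\ell+1$.

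In both cases Proposition \ref{proplayers} and Lemma \ref{lemobs} contradict $E_g(\Lambda)=\LP(g)$. Thus $d=8$ or $d=24$, and in the latter case $a_1=0$ by Proposition \ref{proplayers}. These properties characterize $E_8$ and the Leech lattice among even unimodular lattices \cite{CS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The ``only if'' part follows from Theorems \ref{thm2} and \ref{thm3}. For $E_8$ and the Leech lattice, \cite{CKMRV} provides an auxiliary function satisfying \eqref{sharp} for each Gaussian. The case of a general $g$ follows by approximating it from below by finite positive sums of Gaussians. Finally, the minimum of $E_g$ among lattices of density one is attained, by Mahler's compactness theorem. This gives the strict inequality.
\end{proof}

\subsection{Questions}

\noindent In dimension $3$, Step 2 of the proof of Proposition \ref{proplandau} requires a bound on $\|m\|\,\|m^*\|$ that we were not able to obtain.

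\begin{question}
Does Theorem \ref{thm4} hold without the decay assumption?
\end{question}

\noindent Our results concern lattices only. If the bound $\LP(g)$ were sharp in a dimension $d\ge4$ other than $8$ and $24$, then by Theorem \ref{thm1} no lattice would be a ground state for $g$.

\begin{question}
Does Theorem \ref{thm1} remain true for periodic configurations which are not Bravais lattices?
\end{question}

\end{document}
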